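\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\pres}[2]{\langle #1\;\vert\;#2\rangle}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\new}{new}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{coralph}[theoremalph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The Cowling--Haagerup constant and the von Neumann algebras of random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the Cowling--Haagerup constant $\Lambda$ of a random group with $n$ generators and relators of length $k$ at density $d$. For $1/4<d<1/2$, where the group is infinite and has Property (T), we prove that $\log\Lambda$ has order $k$. There is an absolute constant $d_{0}>1/4$ such that, for $d<d_{0}$, $\Lambda$ is equal to $\max\{1,(2n-1)^{(d-1/4)k/2}\}$ up to a polynomial factor in $k$. It follows that random Kazhdan groups give infinitely many $\mathrm{II}_{1}$ factors and measure equivalence classes. For $1/4<d<d_{0}$, and given $n$ and $k$, the von Neumann algebra of a random group remembers its density.
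\end{abstract}

\section{Introduction}
\subsection{Random Kazhdan groups and their von Neumann algebras}

Gromov introduced random presentations in \cite{gromov} in order to ask what a typical finitely presented group looks like. We begin by fixing the model.

Let $n\geq 2$, $k\geq 3$, $0<d<1$, and write $q=2n-1$. Let $F_{n}$ be the free group on a set $A_{n}$ of size $n$, and let $\mathcal{C}(n,k)$ consist of its cyclically reduced words of length $k$. Choose $R$ uniformly among the subsets of $\mathcal{C}(n,k)$ of size $N=\lfloor q^{dk}\rfloor$, and set $\Gamma=\pres{A_{n}}{R}$. We write $\Gamma\sim\Gamma(n,k,d)$. In the \emph{density model} $k$ tends to infinity, and in the \emph{$k$-angular model} $n$ does. We work in the density model unless we say otherwise, and \emph{a.a.s.} means with probability tending to $1$.

For $d<1/2$, a.a.s.\ $\Gamma$ is infinite, torsion-free and hyperbolic \cite{gromov,invitation}. It has Property (T) for $d>1/3$, by work of \.{Z}uk \cite{zuk} and Kotowski--Kotowski \cite{kotowski} when $3$ divides $k$, and of Ashcroft \cite{ashcroftT} for all $k$. The threshold is now known to be $1/4$: Ashcroft \cite{ashcroftnoT} disproved Property (T) below this density, and Oppenheim \cite{oppenheim} proved it above.

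The interval $(1/4,1/2)$ therefore supplies a very large family of infinite Kazhdan groups, and Ollivier \cite[IV.b]{invitation} asks how different the groups at different densities are. Many of them are told apart up to quasi-isometry by the conformal dimension of the boundary \cite{mackay,drutumackay,frost}. However, Property (T) is above all a source of rigidity for measure equivalence and for the group von Neumann algebra $L(\Gamma)$, and Connes \cite{connes} asked how much of a Kazhdan group is remembered by $L(\Gamma)$. As far as we know, it has not been shown that random Kazhdan groups give more than one such algebra. The $\ell^{2}$-Betti numbers do not separate their measure equivalence classes either, since only one of them is non-zero.

We use the \emph{Cowling--Haagerup constant} $\Lambda(G)\in[1,\infty]$, whose definition is recalled in Section \ref{sec: multipliers}. Cowling and Haagerup \cite{cowlinghaagerup} showed that it equals $2m-1$ for lattices in $Sp(m,1)$, $m\geq 2$, and so distinguished the von Neumann algebras of these Kazhdan groups. Ozawa \cite{ozawahyp} proved that it is finite for every hyperbolic group. It equals $1$ for cubulated groups \cite{guentnerhigson,mizuta}, and hence for random groups at densities below $1/6$ \cite{ollivierwise}. We know of no earlier estimate of its growth for random Kazhdan groups.

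\begin{theoremalph}\label{mainthm: order}
Let $n\geq 2$, $1/4<d<1/2$, and $\Gamma\sim\Gamma(n,k,d)$. There is a constant $C=C(d)$ such that a.a.s.
$$k^{-3}q^{(d-1/4)k/2}\leq\Lambda(\Gamma)\leq q^{Ck}.$$
The lower bound holds simultaneously for all infinite quotients of $\Gamma$.
\end{theoremalph}

In particular, $\Lambda$ is unbounded on hyperbolic groups with two generators and cohomological dimension two. Our second theorem shows that the lower bound is sharp on an interval of densities. Throughout, we write
$$D=\max\{1,q^{(d-1/4)k}\}.$$

\begin{theoremalph}\label{mainthm: sharp}
There are absolute constants $d_{0}>1/4$ and $C$ with the following property. Let $n\geq 2$, $0<d<d_{0}$, and $\Gamma\sim\Gamma(n,k,d)$. Then a.a.s.
$$k^{-3}\sqrt{D}\leq\Lambda(\Gamma)\leq k^{C}\sqrt{D}.$$
\end{theoremalph}

Thus $k^{-1}\log_{q}\Lambda(\Gamma)$ converges in probability to $\frac{1}{2}\max\{0,d-\frac{1}{4}\}$ for $d<d_{0}$. The value of $d_{0}$ given by our proof is very close to $1/4$, and we do not determine the exponent between $d_{0}$ and $1/2$. We obtain the following rigidity statement.

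\begin{coralph}\label{maincor}
Let $d,d'\in(1/4,1/2)$, $\Gamma\sim\Gamma(n,k,d)$, and $\Gamma'\sim\Gamma(n,k',d')$. There is a constant $C'=C'(d,d')$ such that the following holds as $k\rightarrow\infty$. Suppose that
\begin{enumerate}[label=$\roman*)$]
\item $k'=k$ and $d<\min\{d',d_{0}\}$, or
\item $d'=d<d_{0}$ and $k'\geq k+C'\log k$, or
\item $k'\geq C'k$.
\end{enumerate}
Then a.a.s.\ $L(\Gamma')$ does not embed in any amplification of $L(\Gamma)$, and $\Gamma'$ is not measure equivalent to $\Gamma$.
\end{coralph}

The lower bounds come from an inequality that is uniform in $n$ and $k$.

\begin{theoremalph}\label{mainthm: uniform}
There is an absolute constant $c>0$ with the following property. Let $n\geq 2$, $k\geq 3$, $d\leq 1/2$, and $a=\lceil(\lfloor k/2\rfloor+1)/2\rceil$. With probability at least $1-q^{-k}$, every infinite quotient $G$ of $\Gamma\sim\Gamma(n,k,d)$ satisfies
$$\Lambda(G)\geq c\sqrt{\frac{N}{q^{a}k^{5}\log q}}.$$
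\end{theoremalph}

This also applies to the $k$-angular model. For example, in \.{Z}uk's triangular model at density $1/3<d<1/2$ it gives $\Lambda(\Gamma)\geq n^{(3d-1)/2-o(1)}$.

\subsection{Structure of the paper and some notation}

The idea of the lower bound is as follows. A relator identifies a word slightly longer than $k/2$ with a slightly shorter one. Cutting each of these words in the middle gives two random graphs, which are expanders once $d>1/4$. Cutting relators into four pieces is also the starting point of \cite{oppenheim}. Expansion shows that the averages of a multiplier over successive steps of a random walk are almost equal. These errors have to be summed over infinitely many steps, which we do by bounding them by martingale increments. This last step is modelled on the analysis of radial multipliers on trees by Haagerup--Steenstrup--Szwarc \cite{hss}.

For the upper bound we follow Ozawa \cite{ozawahyp} in using the functions $z^{|g|}$, but we estimate their norms differently. We place each geodesic segment of length $O(k)$ in a convex subcomplex with a bounded number of faces, using a closure operation in the style of Hrushovski \cite{hrushovski}. Near density $1/4$ we show that two such subcomplexes interact through at most one further face. There are roughly $D$ candidates for this face, and they contribute the factor $\sqrt{D}$.

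Section \ref{sec: multipliers} collects facts about multipliers. Section \ref{sec: criterion} gives a spectral criterion for $\Lambda$ to be large, and studies the random graphs to which it is applied. Sections \ref{sec: closed} and \ref{sec: shortcuts} concern the geometry of the Cayley complex. The main theorems are proved in Section \ref{sec: proofs}.

We write $\dist$ for the word metric, $|x|=\dist(1,x)$, and
$$(x|y)=\tfrac{1}{2}\big(|x|+|y|-\dist(x,y)\big).$$
The length of a path $\alpha$ is $|\alpha|$, and $\one[\cdot]$ is the indicator of a statement. Lengths such as $k/10$ are rounded to integers where necessary.

\section{Multipliers and their norms}\label{sec: multipliers}

\begin{definition}
The \emph{norm} $\|K\|$ of a kernel $K:G\times G\rightarrow\mathbb{C}$ is the infimum of the numbers $M$ for which there are maps $\xi,\zeta$ from $G$ to a Hilbert space with
$$K(x,y)=\langle\xi(x),\zeta(y)\rangle,\qquad\|\xi(x)\|^{2}\leq M,\qquad\|\zeta(y)\|^{2}\leq M.$$
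The norm of a function $\varphi$ on $G$ is that of the kernel $\varphi(x^{-1}y)$. The constant $\Lambda(G)$ is the infimum of the numbers $M$ for which there are finitely supported functions of norm at most $M$ converging pointwise to $1$.
\end{definition}

Direct sums and tensor products show that the norm is subadditive and submultiplicative under pointwise operations. We use the following known properties of $\Lambda$.

\begin{theorem*}[{\cite{cowlinghaagerup}, \cite[\S 12.3]{brownozawa}, \cite{cowlingzimmer,jolissaint}}]
Let $G,G'$ be countable groups whose von Neumann algebras are $\mathrm{II}_{1}$ factors. If $L(G')$ embeds in an amplification of $L(G)$, then $\Lambda(G')\leq\Lambda(G)$. If $G$ and $G'$ are measure equivalent, then $\Lambda(G)=\Lambda(G')$.
\end{theorem*}

\begin{lemma}\label{lem: messages}
Let $K$ take values in $\{0,1\}$, and suppose that $K(x,y)$ depends on $y$ only through some datum $b(y)$. Suppose that for each $x$ at most $p$ values of $b$ give $K=1$. Then $\|K\|\leq\sqrt{p}$. The same is true with $x$ and $y$ exchanged.
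\end{lemma}
\begin{proof}
Let $\xi(x)$ be the indicator function of these values, let $\zeta(y)$ be the basis vector indexed by $b(y)$, and rescale.
\end{proof}

In particular, any kernel $\one[b'(x)=b(y)]$ has norm at most $1$. For a finitely generated group and $t\in\frac{1}{2}\mathbb{Z}$ with $t\geq 0$, let
$$K_{t}(x,y)=\one[(x|y)\geq t].$$
The next lemma is a variant of the scheme in \cite{ozawahyp}.

\begin{lemma}\label{lem: reduction}
$\Lambda(G)\leq 2\sup_{t}\|K_{t}\|$.
\end{lemma}
\begin{proof}
Let $M>\sup_{t}\|K_{t}\|$ and choose corresponding maps $\xi_{t},\zeta_{t}$. Since $(x|y)\leq\min\{|x|,|y|\}$, we may take them to vanish at points of length less than $t$. Let $0<z<1$, $c_{0}=1$, and $c_{t}=1-z$ for $t>0$. Then
$$z^{\dist(x,y)}=\sum_{t}c_{t}z^{|x|-t}z^{|y|-t}K_{t}(x,y).$$
Taking the direct sum of the vectors $\sqrt{c_{t}}z^{|x|-t}\xi_{t}(x)$, and similarly for $y$, we see that the function $z^{|g|}$ has norm at most $M(1+(1-z)\sum_{j\geq 0}z^{j})=2M$. Next,
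$$\one[\dist(x,y)=m]=\sum_{t}(K_{t}-K_{t+1/2})(x,y)\,\one\big[|x|-t=m-(|y|-t)\big].$$
Each summand has norm at most $2M$, and vanishes unless $|x|-t$ and $|y|-t$ lie in $[0,m]$. A given $x$ or $y$ is therefore involved in at most $2m+1$ summands, and the sum has norm at most $2M(2m+1)$. Hence $z^{|g|}$ is the limit in norm of its restrictions to balls. Now let $z\rightarrow 1$.
\end{proof}

\section{A spectral criterion for a large constant}\label{sec: criterion}
\subsection{The criterion}

Let $S_{m}$ be the set of reduced words of length $m$ in $F_{n}$, and let $\chi_{m}$ be the uniform probability measure on $S_{m}$. We view measures as elements of the group algebra. For $u\in F_{n}$ let $\pi(u)=1/|S_{|u|}|$.

\begin{definition}
Let $m\geq 1$ and $V_{m}=S_{\lfloor m/2\rfloor}\cup S_{\lceil m/2\rceil}$. Write $w\in S_{m}$ as $u^{-1}v$, with $|u|=\lfloor m/2\rfloor$ and $|v|=\lceil m/2\rceil$, and let
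$$b_{w}=\pi(u)^{-1/2}e_{u}-\pi(v)^{-1/2}e_{v}\in\mathbb{R}^{V_{m}}.$$
For a measure $\nu$ on $S_{m}$, define the matrix $\Delta(\nu)=\sum_{w}\nu(w)b_{w}b_{w}^{T}$.
\end{definition}

This is a normalised Laplacian of the graph on $V_{m}$ in which $u$ and $v$ are joined with weight $\nu(u^{-1}v)$. Matrices are given the operator norm.

\begin{lemma}\label{lem: criterion}
Let $G$ be an infinite quotient of $F_{n}$ and let $1\leq l<m$. Let $\nu,\nu'$ be probability measures on $S_{m},S_{l}$ such that
$$\sum_{w}\nu(w)(w+w^{-1})=\sum_{w}\nu'(w)(w+w^{-1})\quad\text{in }\mathbb{C}[G].$$
If $\|\Delta(\nu)-\Delta(\chi_{m})\|\leq\epsilon$ and $\|\Delta(\nu')-\Delta(\chi_{l})\|\leq\epsilon$, then $\Lambda(G)\geq 1/(22\epsilon m^{2})$.
\end{lemma}
\begin{proof}
Let $\varphi$ be a finitely supported function on $G$, extended linearly to $\mathbb{C}[G]$. Write $\varphi(x^{-1}y)=\langle\xi(x),\zeta(y)\rangle$ with $\|\xi\|^{2},\|\zeta\|^{2}\leq M$. Let $\mu=(1+\chi_{1})/2$.

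\emph{Step 1: a telescoping sum.} For $j\geq 1$ we have $(q+1)\chi_{1}\chi_{j}=q\chi_{j+1}+\chi_{j-1}$. Hence $\chi_{j}=P_{j}(\chi_{1})$ for a polynomial $P_{j}$ with $P_{j}(1)=1$, and in particular the $\chi_{j}$ and $\mu$ commute. The numbers $p_{j}=P_{j}'(1)$ satisfy $p_{1}-p_{0}=1$ and
$$q(p_{j+1}-p_{j})=q+1+(p_{j}-p_{j-1}),$$
so that $p_{j+1}-p_{j}\geq 1$ for all $j$. Therefore $\chi_{l}-\chi_{m}=(1-\mu)\psi(\mu)$ for a polynomial $\psi$ with $\psi(1)=2(p_{m}-p_{l})\geq 2$. As $G$ is infinite, $\mu^{s}$ tends to zero pointwise on $G$. It follows that
\begin{equation}\label{eq: telescope}
\varphi(\psi(\mu))=\sum_{s\geq 0}\varphi\big(\mu^{\lfloor s/2\rfloor}(\chi_{l}-\chi_{m})\mu^{\lceil s/2\rceil}\big).
\end{equation}

\emph{Step 2: a single term.} For a signed measure $\lambda$ let $E(\lambda)=\sum_{w}\lambda(w)(2-w-w^{-1})$. By assumption, in $\mathbb{C}[G]$,
$$2(\chi_{l}-\chi_{m})=E(\chi_{m}-\nu)-E(\chi_{l}-\nu').$$
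Let $\xi_{i}(g)=\sum_{h}\mu^{i}(h)\xi(gh)$, and define $\zeta_{j}$ similarly. For $w=u^{-1}v$ and \emph{any} $p\in G$,
$$\varphi\big(\mu^{i}(2-w-w^{-1})\mu^{j}\big)=\langle\xi_{i}(pu)-\xi_{i}(pv),\zeta_{j}(pu)-\zeta_{j}(pv)\rangle.$$
This is the form $b_{w}b_{w}^{T}$ evaluated on the vector-valued functions
$$u\mapsto\sqrt{\pi(u)}\,(\xi_{i}(pu)-\xi_{i}(p)),\qquad u\mapsto\sqrt{\pi(u)}\,(\zeta_{j}(pu)-\zeta_{j}(p)).$$
Let $\mathcal{E}_{i}(\xi,p)=\sum_{u\in V_{m}\cup V_{l}}\pi(u)\|\xi_{i}(pu)-\xi_{i}(p)\|^{2}$. The two spectral assumptions give
\begin{equation}\label{eq: one term}
\big|\varphi\big(\mu^{i}(\chi_{l}-\chi_{m})\mu^{j}\big)\big|\leq\epsilon\,\mathcal{E}_{i}(\xi,p)^{1/2}\mathcal{E}_{j}(\zeta,p)^{1/2}.
\end{equation}

\emph{Step 3: summing the energies.} We claim that for every $H\geq 0$,
\begin{equation}\label{eq: energy}
\sum_{i=0}^{H}\E_{p\sim\mu^{H-i}}\,\mathcal{E}_{i}(\xi,p)\leq 22m^{2}M,
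\end{equation}
and likewise for $\zeta$. Let $\nabla_{i}(g)=\E_{s\sim\chi_{1}}\|\xi_{i}(gs)-\xi_{i}(g)\|^{2}$. Two independent samples from $\mu$ consist of the identity and one letter with probability $1/2$. Comparing with the variance of $\xi_{i}(gh)$ for $h\sim\mu$, we obtain
$$\tfrac{1}{4}\nabla_{i}(g)\leq\E_{h\sim\mu}\|\xi_{i}(gh)\|^{2}-\|\xi_{i+1}(g)\|^{2}.$$
Average this over $g\sim\chi_{r}\mu^{H-i}$ and sum over $i$. The right-hand side telescopes, so for every $r$,
\begin{equation}\label{eq: martingale}
\sum_{i=0}^{H}\E_{g\sim\chi_{r}\mu^{H-i}}\nabla_{i}(g)\leq 4M.
\end{equation}
Now let $u\sim\chi_{a}$. Its prefix of length $r$ has law $\chi_{r}$, and given this prefix, the law of the next letter is at most $\frac{4}{3}\chi_{1}$. By the Cauchy--Schwarz inequality along $u$,
$$\E_{p\sim\mu^{H-i}}\E_{u\sim\chi_{a}}\|\xi_{i}(pu)-\xi_{i}(p)\|^{2}\leq\frac{4a}{3}\sum_{r<a}\E_{g\sim\mu^{H-i}\chi_{r}}\nabla_{i}(g).$$
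Since $\mu$ commutes with $\chi_{r}$, \eqref{eq: martingale} bounds the sum of this over $i$ by $16a^{2}M/3$. The set $V_{m}\cup V_{l}$ is a union of at most four spheres of radius at most $m$, and \eqref{eq: energy} follows.

Finally, take $i\leq H$ and $j\in\{i,i+1\}$, and average \eqref{eq: one term} over $p\sim\mu^{H-i}$. Sum over $i$ and $j$, using the Cauchy--Schwarz inequality and \eqref{eq: energy} for $H$ and $H+1$. Letting $H\rightarrow\infty$ in \eqref{eq: telescope}, we find that $|\varphi(\psi(\mu))|\leq 44\epsilon m^{2}M$. As $\varphi$ tends pointwise to $1$, the left-hand side tends to $\psi(1)\geq 2$.
\end{proof}

\subsection{The spectra of the random graphs}

We use the matrix Bernstein inequality.

\begin{theorem*}[{\cite[Theorem 1.4]{tropp}}]
Let $Y_{1},\hdots,Y_{N}$ be independent symmetric $p\times p$ random matrices with mean zero and $\|Y_{i}\|\leq B$. Let $v=\|\sum_{i}\E Y_{i}^{2}\|$. Then
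$$\mathbb{P}\Big(\Big\|\sum_{i}Y_{i}\Big\|\geq s\Big)\leq 2p\exp\Big(\frac{-s^{2}}{2v+2Bs/3}\Big).$$
\end{theorem*}

\begin{lemma}\label{lem: random laplacian}
There is an absolute constant $C$ with the following property. Let $a$ be as in Theorem \ref{mainthm: uniform}, let $N\leq q^{k/2}$, and suppose that
$$\epsilon:=C\sqrt{q^{a}k\log q/N}\leq 1.$$
Let $1\leq m\leq\lfloor k/2\rfloor+1$. Choose $N$ independent uniform elements of $\mathcal{C}(n,k)$, and let $\nu$ be the empirical distribution of their subwords in $m$ prescribed consecutive positions. Then $\|\Delta(\nu)-\Delta(\chi_{m})\|\leq\epsilon$ with probability at least $1-q^{-k}/2$.
\end{lemma}
\begin{proof}
Let $B$ be the $2n\times 2n$ zero-one matrix recording which letters may follow each other in a reduced word. It acts as $q$ on constant vectors and as an isometry on their orthogonal complement, so the entries of $B^{j}$ are $q^{j}/2n+O(1)$. The number of ways to complete $w\in S_{m}$ to an element of $\mathcal{C}(n,k)$ is an entry of $B^{k-m+1}$. Hence the law $\bar{\nu}$ of one subword satisfies $\bar{\nu}(w)=(1+O(q^{-(k-m)}))\chi_{m}(w)$.

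The inequality $|s-s'|^{2}\leq 2|s|^{2}+2|s'|^{2}$ gives $\|\Delta(\chi_{m})\|\leq 4$. The matrices $b_{w}b_{w}^{T}$ are positive semi-definite, so
$$\|\Delta(\bar{\nu})-\Delta(\chi_{m})\|=O(q^{-(k-m)})=O(q^{-k/4}).$$
Since $a\geq k/4$, we have $\epsilon\geq Cq^{-k/8}$, and this error is at most $\epsilon/2$ when $C$ is large.

Now apply the Bernstein inequality to the $N$ matrices $b_{w}b_{w}^{T}-\Delta(\bar{\nu})$. We have $\|b_{w}\|^{2}\leq 3q^{a}$, so that $B=O(q^{a})$ and $v=O(Nq^{a})$ in that inequality, while $p\leq 3q^{a}$. Taking $s=\epsilon N/2$ and $C$ large gives the result.
\end{proof}

\section{Closed subcomplexes of the Cayley complex}\label{sec: closed}

Fix $d\leq\bar{d}<1/2$ and $0<\varepsilon\leq(1/2-\bar{d})/4$, and let
$$\kappa=1-\bar{d}-2\varepsilon,\qquad\eta=\kappa-1/2>0.$$
Let $X$ be the Cayley complex of $\Gamma\sim\Gamma(n,k,d)$. In this section, implied constants depend only on $\bar{d}$ and $\varepsilon$. We work on the a.a.s.\ events described in the next two results.

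\begin{theorem}[Ollivier \cite{olliviersc}]\label{thm: ollivier}
A.a.s.\ every reduced van Kampen diagram $Y$ over $\Gamma$ with $|Y|$ faces satisfies $|\partial Y|\geq(1-2d-\varepsilon)k|Y|$. Moreover, $\Gamma$ is hyperbolic with constant at most an absolute multiple of $k/(1-2d)^{2}$.
\end{theorem}

In particular, the girth of the Cayley graph is at least $(1-2d-\varepsilon)k$. We fix $\delta\geq k$, a multiple of $k$ depending only on $\bar{d}$, such that points of a geodesic triangle which are identified in the comparison tripod are at most $\delta$ apart.

We identify sets of faces and sets of edges with chains modulo $2$. A van Kampen diagram for a closed walk gives a \emph{filling}: a set of faces whose boundary is the walk, modulo $2$. A closed walk of length $O(k)$ has a filling with $O(1)$ faces.

The following is a form of the non-planar isoperimetric inequality of \cite{odrzygozdz,grubermackay,tsai}. We include the short proof.

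\begin{lemma}\label{lem: sparse}
For any fixed $F'$, a.a.s.\ every set $\F$ of at most $F'$ faces of $X$ has at least $(1-d-\varepsilon)k|\F|$ distinct edges.
\end{lemma}
\begin{proof}
Each side of a face has a \emph{position}: a relator together with an index modulo $k$. Distinct sides lying on the same edge have distinct positions. Cut the face boundaries into boundedly many arcs that are shorter than half the girth. Two such arcs share at most one maximal subpath. Thus all coincidences between sides are recorded by boundedly many pairs of intervals in relators, and there are $k^{O(1)}$ possible records.

Let $m(r)$ be the number of faces of $\F$ labelled by $r$. Order the relators by decreasing $m$, and order the positions lexicographically. Call a position \emph{initial} if none of its sides shares an edge with a side at an earlier position. Sides at initial positions lie on distinct edges. Let $u_{s}$ be the number of relators with $m(r)\geq s$, and let $I_{s}$ be the number of their initial positions. Then $\F$ has at least $\sum_{s\geq 1}I_{s}$ edges, and $|\F|=\sum_{s\geq 1}u_{s}$.

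Given the record, the letter at a non-initial position is determined by an earlier letter. So at most $(2n)^{u_{s}}q^{I_{s}}$ tuples of $u_{s}$ distinct words fit it. Each is contained in $R$ with probability at most $(2q^{(d-1)k})^{u_{s}}$. By a union bound, a.a.s.\ $I_{s}\geq(1-d-\varepsilon)ku_{s}$ in every case.
\end{proof}

\subsection{Closures and convexity}

\begin{definition}
Let $A$ be a subcomplex of $X$, and let $\F$ be a set of faces that are not in $A$. Let $\new(\F|A)$ be the number of edges of these faces that are not in $A$. For $\kappa'>1/2$, we say that $A$ is \emph{$\kappa'$-closed} if it is connected and $\new(\F|A)>\kappa'k|\F|$ for every such non-empty $\F$ with at most $F$ faces.
\end{definition}

Here $F$ is a large constant. The subcomplexes and walks used below have size $O(k)$, with constants that do not depend on $F$. We may therefore choose $F$ so that all the fillings we need have at most $F-2$ faces. In one place we adjoin two faces to a closed subcomplex, which lowers $F$ by two and is harmless.

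\begin{lemma}\label{lem: closure}
A geodesic $\gamma$ of length $O(k)$ lies in a $\kappa$-closed subcomplex consisting of $\gamma$ and at most $|\gamma|/(\varepsilon k)$ faces.
\end{lemma}
\begin{proof}
Start with $\gamma$, and repeatedly adjoin a minimal set of faces violating the inequality in the definition. By Lemma \ref{lem: sparse} and minimality, no part of this set is disconnected from the rest of the complex. When $f$ faces have been added there are at most $|\gamma|+\kappa kf$ edges. Lemma \ref{lem: sparse} gives at least $(\kappa+\varepsilon)kf$ edges, so $f\leq|\gamma|/(\varepsilon k)$ at every stage, and the process stops.
\end{proof}

We record three counting observations. First, let $\alpha$ be a geodesic and $Z$ a cycle modulo $2$. Then
\begin{equation}\label{eq: half}
|Z\cap\alpha|\leq|Z\setminus\alpha|.
\end{equation}
Indeed, $Z$ crosses between two consecutive spheres about the start of $\alpha$ an even number of times, while $\alpha$ does so at most once.

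Secondly, write $\partial\F=Z_{0}+Z_{1}$, where $Z_{0}$ lies in $A$ and $Z_{1}$ has no edge in $A$. An edge of $\F$ that is not in $\partial\F$ is covered by at least two sides. Hence
\begin{equation}\label{eq: new}
2\new(\F|A)\leq k|\F|+|Z_{1}|-|Z_{0}|.
\end{equation}

Thirdly, let $\alpha$ be a walk between points $z_{1},z_{2}$ of $A$, and let $s$ be the number of its steps along edges of $A$. Close it up by a path in $A$, and let $\F$ consist of the faces of a filling that are not in $A$. Then $Z_{1}$ is the set of edges outside $A$ that $\alpha$ traverses an odd number of times. Together with the $s$ steps, $Z_{0}$ joins $z_{1}$ to $z_{2}$. So \eqref{eq: new} gives
\begin{equation}\label{eq: walk}
2\new(\F|A)\leq k|\F|+|Z_{1}|+s-\dist(z_{1},z_{2}).
\end{equation}

Let $r_{0}=\delta+\delta/\eta+2$.

\begin{lemma}\label{lem: convex}
\begin{enumerate}[label=$\roman*)$]
\item Let $A$ be $\kappa'$-closed, and let $\alpha$ be a walk between $z_{1},z_{2}\in A$ with $|\alpha|\leq\dist(z_{1},z_{2})+(2\kappa'-1)k$. Then $\alpha$ traverses every edge outside $A$ an even number of times. In particular, every geodesic between points of $A$ lies in $A$.
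\item Let $A$ be $\kappa$-closed, and let $\alpha$ be a geodesic whose endpoints are within $\delta$ of $A$. Then every vertex of $\alpha$ at distance at least $r_{0}$ from both endpoints lies in $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i)$, \eqref{eq: walk} gives $\new(\F|A)\leq k|\F|/2+(\kappa'-1/2)k$. Therefore $\F$ is empty, and so is $Z_{1}$.

For $ii)$, join the endpoints to $A$ by paths $\beta_{1},\beta_{2}$ of length at most $\delta$, close up in $A$, and take a filling. Suppose that $e$ is an edge of $\alpha$ outside $A\cup\beta_{1}\cup\beta_{2}$. Among the faces of the filling that are not in $A$, call two adjacent if they share an edge outside $A$. Let $\F$ be the component of a face containing $e$.

For this $\F$, the set $Z_{1}$ lies in $\alpha\cup\beta_{1}\cup\beta_{2}$. Let $b\leq 2\delta$ be the number of its edges that are not on $\alpha$. By \eqref{eq: half} we have $|Z_{1}|\leq|Z_{0}|+2b$, so \eqref{eq: new} gives $\new(\F|A)\leq k|\F|/2+b$. Hence $\eta k|\F|<b$. Thus $\F$ meets $\beta_{1}\cup\beta_{2}$ and has diameter at most $k|\F|/2<\delta/\eta$. It follows that $e$ is within $\delta+\delta/\eta$ of an endpoint of $\alpha$.
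\end{proof}

\subsection{Computing Gromov products locally}

Let $\ell=12r_{0}$, and fix $t\geq 0$. For each $x$ with $|x|\geq t$, choose a geodesic from $1$ to $x$, and let $x_{i}$ be its point at distance $i$ from $1$. Using Lemma \ref{lem: closure}, choose a $\kappa$-closed subcomplex $A(x)$ containing all the $x_{i}$ with $|i-t|\leq\ell$. It has $O(1)$ faces and $O(k)$ vertices.

We also choose an integer $j(x)$ and a set $W(x)\subseteq A(x)$. If $|x|\leq t+\ell$, let $j(x)=|x|$ and $W(x)=\{x\}$. Otherwise, for the integers $j\in[t+\ell/3,t+2\ell/3]$, consider the disjoint sets
$$\{w\in A(x)\;:\;\dist(x,w)=|x|-j,\ \dist(w,x_{j})\leq\delta\}.$$
Let $W(x)$ be a smallest of these, and let $j(x)$ be its index. In both cases $x_{j(x)}\in W(x)$ and $|W(x)|=O(1)$.

For $|x|,|y|\geq t$, let
$$\rho=\dist(W(x),W(y)),\qquad T=j(x)+j(y)-2t.$$
Note that $T\leq 2\ell$. By the triangle inequality,
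\begin{equation}\label{eq: through W}
\dist(x,y)\leq|x|+|y|-2t+\rho-T.
\end{equation}

\begin{lemma}\label{lem: local}
Suppose that $(x|y)\geq t$. Then $A(x)$ and $A(y)$ share a vertex within $\ell+\delta$ of $x_{\lfloor t\rfloor}$. Moreover, either $\rho\leq T-k$ or \eqref{eq: through W} is an equality. Consequently, for all $|x|,|y|\geq t$,
$$K_{t}(x,y)=\one[A(x)\cap A(y)\neq\emptyset\text{ and }\rho\leq T].$$
\end{lemma}
\begin{proof}
If $t\leq\ell$, both subcomplexes contain $1$. Otherwise, the segment of points $y_{i}$ with $t-\ell\leq i\leq t$ has its endpoints within $\delta$ of $A(x)$. Its middle vertex lies in $A(x)$ by Lemma \ref{lem: convex}.

Suppose that $(x|y)\geq t+2\delta$, and let $i=\lceil t+\delta\rceil$. Passing from $x_{j(x)}$ to $y_{j(y)}$ through $x_{i}$ and $y_{i}$ gives $\rho\leq j(x)+j(y)-2i+\delta\leq T-k$.

Suppose instead that $(x|y)<t+2\delta$, and let $\alpha$ be a geodesic from $x$ to $y$. We claim that its point at distance $|x|-j(x)$ from $x$ lies in $W(x)$. This is clear if $|x|\leq t+\ell$. Otherwise, for $t+2\delta\leq i\leq t+\ell$, the point of $\alpha$ at distance $|x|-i$ from $x$ is within $\delta$ of $x_{i}$. The claim follows by applying Lemma \ref{lem: convex} to this part of $\alpha$. In the same way, $\alpha$ later passes through $W(y)$, so \eqref{eq: through W} is an equality.

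In both cases $\rho\leq T$. Conversely, $\rho\leq T$ implies $(x|y)\geq t$ by \eqref{eq: through W}.
\end{proof}

\begin{lemma}\label{lem: crude}
We have $\sup_{t}\|K_{t}\|\leq q^{O(k)}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem: local}, $K_{t}(x,y)$ depends on $y$ only through $j(y)$, $W(y)$, and the $1$-skeleton of $A(y)$. If $K_{t}(x,y)=1$, this graph is traced out by a walk of length $O(k)$ starting at one of the $O(k)$ vertices of $A(x)$. For each $x$ there are $q^{O(k)}$ such data, and Lemma \ref{lem: messages} applies.
\end{proof}

\section{Shortcuts at densities close to $1/4$}\label{sec: shortcuts}

We now take $\bar{d}=1/4+\theta$ and $\varepsilon=\theta$, so that $\kappa=3/4-3\theta$. Here $\theta>0$ is a small absolute constant. Until Section \ref{subsec: norm}, implied constants do not depend on $\theta$. In particular $\delta$ and $\ell$ are $O(k)$ in this sense. We choose $\theta$ last, to satisfy the finitely many conditions that appear below.

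\subsection{Geodesics leaving a closed subcomplex}

\begin{lemma}\label{lem: faces}
The Cayley graph has girth at least $0.9k$, and the boundary of each face is embedded. If $A$ is $0.7$-closed and $\sigma$ is a face not in $A$, then $\partial\sigma\cap A$ is connected.
\end{lemma}
\begin{proof}
A reduced diagram for a simple loop is a disc. If it has one face then the loop has length $k$. Otherwise the loop has length at least $(1-6\theta)k$, by Theorem \ref{thm: ollivier}. This proves the first two claims.

If $\partial\sigma\cap A$ is disconnected, then some arc of $\partial\sigma$ of length at most $k/2$ has its endpoints in $A$ and no edge in $A$. By Lemma \ref{lem: convex} these endpoints are less than $0.1k$ apart, and the arc is not geodesic. This gives a loop of length less than $0.6k$, which is impossible.
\end{proof}

By \eqref{eq: half}, a face contains at most $k/2$ edges of any geodesic.

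\begin{lemma}\label{lem: approach}
There is an absolute constant $M$ with the following property. Let $h=\dist(y,\cdot)$, and let $\gamma_{1},\gamma_{2}$ be segments of geodesics from $y$ on which $h$ ranges over the same interval of length $Mk$. If their corresponding endpoints are at most $\delta$ apart, then $\dist(\gamma_{1},\gamma_{2})\leq 0.3k$.
\end{lemma}
\begin{proof}
Suppose not. Join corresponding endpoints by geodesics, and let $Y$ be a reduced diagram for the resulting quadrilateral. For a face $\sigma$ of $Y$, let $e(\sigma)$ be the number of its sides on the parts $\gamma_{1},\gamma_{2}$ of $\partial Y$. Then $e(\sigma)\leq k/2$, and $e(\sigma)\leq 0.4k$ if $\sigma$ meets both segments.

An edge of $\gamma_{1}\cup\gamma_{2}$ that lies on no face is traversed twice by $\partial Y$, and so lies on one of the two short geodesics. Hence $\sum e(\sigma)\geq 2Mk-2\delta$. By Theorem \ref{thm: ollivier},
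$$\sum_{\sigma}\Big(\frac{k}{2}-e(\sigma)\Big)\leq\frac{2Mk+2\delta}{1-6\theta}-2Mk+2\delta=O(k)+O(\theta Mk).$$
Call $\sigma$ \emph{rich} if $e(\sigma)\geq 0.495k$. Taking $M$ large and then $\theta$ small, at most $M/10$ faces are not rich. The values of $h$ on a face $\sigma$ form an interval $I(\sigma)$ of length at most $k/2$. So there is an interval of values of length $3k$ that meets $I(\sigma)$ only for rich faces, and that is not attained on the two short geodesics.

Let $\sigma$ be the face on an edge of $\gamma_{1}$ at the centre of this interval. Among the endpoints of the sides of $\sigma$ on $\gamma_{1}$, let $z$ and $z'$ be those with the greatest and least values of $h$. Then $h(z)-h(z')\geq 0.495k$, so both arcs of $\partial\sigma$ from $z$ to $z'$ have length at most $0.505k$. Follow the arc that does not begin along $\gamma_{1}$ for $0.04k$ steps, to reach an edge $e$. The value of $h$ has then dropped by between $0.03k$ and $0.04k$, up to rounding.

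The edge $e$ is not on $\gamma_{1}$, by the girth, and it is too close to $\gamma_{1}$ to be on $\gamma_{2}$. It therefore lies on a second face $\sigma'$, which is rich. If the boundary sides of $\sigma'$ are on $\gamma_{2}$, then each of its vertices is within $0.253k$ of $\gamma_{2}$. This gives $\dist(z,\gamma_{2})<0.3k$, a contradiction.

So they are on $\gamma_{1}$. As $\sigma$ and $\sigma'$ are rich and cover different edges of $\gamma_{1}$, the intervals $I(\sigma)$ and $I(\sigma')$ overlap in length at most $0.01k$. However, $I(\sigma')$ has length at least $0.495k$ and contains a value about $0.03k$ or more from both ends of $I(\sigma)$. This is again a contradiction.
\end{proof}

\begin{lemma}\label{lem: gates}
Let $A$ be $(3/4-15\theta)$-closed. For $i=1,2$, let $\gamma_{i}$ be a geodesic from $z_{i}\in A$ to a common point $y$, meeting $A$ only at $z_{i}$. If $\dist(z_{1},z_{2})=O(k)$, then $\dist(z_{1},z_{2})<0.45k$.
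\end{lemma}
\begin{proof}
Suppose not. By hyperbolicity and Lemma \ref{lem: approach}, there are initial segments $\gamma_{1}',\gamma_{2}'$ of length $O(k)$ whose far endpoints are at most $0.3k$ apart. (If the $\gamma_{i}$ are too short for that lemma to apply, take the whole geodesics.) Choose these segments with the least total length, and join their far endpoints by a geodesic $\beta$.

By minimality, $\dist(\gamma_{1}',\gamma_{2}')\geq 0.3k-1$. Hence every face contains at most $k/2$ edges of $\gamma_{1}'\cup\gamma_{2}'$. Apply \eqref{eq: walk} to the walk formed by $\gamma_{1}'$, $\beta$ and $\gamma_{2}'$, closed up by a geodesic in $A$. Then $|\F|=O(1)$ and $|Z_{1}|+s\leq k|\F|/2+0.3k$. Therefore
$$0\leq\new(\F|A)\leq\tfrac{3}{4}k|\F|-0.075k.$$
So $\F$ is non-empty, and for small $\theta$ it contradicts the closedness of $A$.
\end{proof}

\subsection{There is at most one useful shortcut}

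Let $|x|,|y|\geq t$, and write $A=A(x)$, $B=A(y)$. Let $\dist'$ be the path metric of the $1$-skeleton of $A\cup B$, and let $\rho'=\dist'(W(x),W(y))\in[0,\infty]$.

\begin{definition}
A \emph{shortcut} is a face $\sigma$ together with an oriented arc $\omega$ of $\partial\sigma$, from a vertex $a$ to a vertex $z$, such that:
\begin{enumerate}[label=$\roman*)$]
\item $k/2<|\omega|<k$,
\item $\omega$ is a path in $A$ followed by a path in $B$, and
\item the edge of $\partial\sigma$ preceding $\omega$ is not in $A$, and the edge following $\omega$ is not in $B$.
\end{enumerate}
Its \emph{cost} is $\dist'(W(x),a)+(k-|\omega|)+\dist'(z,W(y))$.
\end{definition}

The cost is the length of a path from $W(x)$ to $W(y)$, so it is at least $\rho$.

\begin{lemma}\label{lem: existence}
Suppose that $(x|y)\geq t$. Then $\rho'\leq\rho+12\theta k$. If $\rho<\rho'$, then there is a shortcut of cost $\rho$.
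\end{lemma}
\begin{proof}
We may assume that $\rho<\rho'$. A geodesic realising $\rho$ meets $A$ in an initial segment and $B$ in a final segment, by Lemma \ref{lem: convex}. Let $\alpha$ be the remaining segment, from $a\in A$ to $z\in B$. Join $a$ and $z$, by geodesics in $A$ and in $B$, to the common vertex given by Lemma \ref{lem: local}. This triangle has perimeter $O(k)$. Let $\F$ consist of the faces of a filling that are in neither $A$ nor $B$.

Then $1\leq|\F|=O(1)$, and $\partial\F=\alpha+\beta$, where $\beta\subseteq A\cup B$ joins $a$ to $z$. In particular $|\alpha|\leq|\beta|$. Suppose that $\F$ has $k|\F|-I$ distinct edges. As $A$ is closed, fewer than $(1/4+3\theta)k|\F|-I$ of them lie in $A$, and the same is true for $B$. Counting sides, we obtain
$$|\beta|<(1/2+6\theta)k|\F|-2I,\qquad k|\F|\leq|\alpha|+|\beta|+2I.$$
It follows that $I\leq 6\theta k|\F|=O(\theta k)$, and that $|\alpha|\geq(1/2-6\theta)k|\F|$.

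Suppose that $|\F|\geq 2$. The points of $\alpha$ at distance at least $0.2k$ from its ends then form a segment longer than $k/2$. A face of $\F$ containing an edge of this segment cannot contain all of it, so its boundary leaves $\alpha$ at some vertex $p$ of the segment. Follow this boundary for $k/10$ steps. By the girth, it does not return to $\alpha$.

Nor does it reach $A$. Otherwise, the walk from $a$ along $\alpha$ to $p$, and then along the face to $A$, would exceed the distance between its ends by at most $0.2k$. It traverses some edge outside $A$ exactly once, contradicting Lemma \ref{lem: convex}. Similarly it does not reach $B$. Thus none of these $k/10$ edges is in $\partial\F$, and each lies on two faces of $\F$. This contradicts $I=O(\theta k)$.

Hence $\F$ is a single face $\sigma$, and $\beta$ is the arc of $\partial\sigma$ complementary to $\alpha$. By Lemma \ref{lem: faces}, it is a path in $A$ followed by a path in $B$. Replacing $\alpha$ by $\beta$ shows that
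$$\rho<\rho'\leq\rho+|\beta|-|\alpha|\leq\rho+12\theta k.$$
In particular $|\beta|>k/2$, and $(\sigma,\beta)$ is a shortcut of cost $\rho$.
\end{proof}

\begin{lemma}\label{lem: uniqueness}
If $\rho'>T$, then at most one shortcut has cost at most $T$.
\end{lemma}
\begin{proof}
Let $(\sigma,\omega)$ be such a shortcut, from $a$ to $z$. Then $\rho\leq T$, so $(x|y)\geq t$. By Lemma \ref{lem: existence} we have $\rho>T-12\theta k$, so \eqref{eq: through W} is an equality by Lemma \ref{lem: local}. Therefore
\begin{equation}\label{eq: near geodesic}
\dist(x,a)+(k-|\omega|)+\dist(z,y)\leq\dist(x,y)+12\theta k.
\end{equation}

Since $\rho'>T$, the face $\sigma$ is in neither $A$ nor $B$. By closedness and Lemma \ref{lem: faces}, $\partial\sigma\cap A$ and $\partial\sigma\cap B$ are arcs shorter than $(1/4+3\theta)k$. By the definition of a shortcut, $\omega$ is their union. So $\omega$ is determined by $\sigma$, each of the two arcs is longer than $(1/4-3\theta)k$, and $|\omega|\leq(1/2+6\theta)k$.

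Let $p$ be reached from $z$ by $s\leq k/4$ steps along $\partial\sigma$, in either direction. Then $\dist(x,p)\leq\dist(x,a)+|\omega|-s$, and \eqref{eq: near geodesic} gives
$$\dist(p,y)\geq\dist(z,y)+s-24\theta k.$$
Hence a geodesic from $z$ to $y$ follows $\partial\sigma$ initially for at most $12\theta k$ steps.

Now suppose that there are two such shortcuts, with faces $\sigma_{1}\neq\sigma_{2}$ and terminal vertices $z_{1},z_{2}$. Each $\sigma_{i}$ has at most $(3/4+3\theta)k=(\kappa+6\theta)k$ edges outside $A$. It follows from the definition that $A\cup\sigma_{i}$ is $(\kappa-6\theta)$-closed, and that $A'=A\cup\sigma_{1}\cup\sigma_{2}$ is $(\kappa-12\theta)$-closed. By Lemma \ref{lem: faces}, $\partial\sigma_{2}\cap(A\cup\sigma_{1})$ is an arc shorter than $(1/4+9\theta)k$. It therefore extends $\partial\sigma_{2}\cap A$ by at most $12\theta k$ edges. The same holds with the indices exchanged.

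Along $\partial\sigma_{i}$, the vertex $z_{i}$ is at distance at least $(1/4-3\theta)k$ from $A$ in both directions. Consequently, in the $1$-skeleton of $A'$, the open balls of radius $(1/4-15\theta)k$ about $z_{1}$ and $z_{2}$ are disjoint arcs of $\partial\sigma_{1}$ and $\partial\sigma_{2}$. As $A'$ is convex, $\dist(z_{1},z_{2})\geq(1/2-30\theta)k$.

A geodesic from $z_{i}$ to $y$ meets $A'$ in an initial segment, and by the above this segment has length at most $12\theta k$. The two geodesics thus leave $A'$ at points at least $(1/2-54\theta)k$ apart. These points are also $O(k)$ apart, since each $z_{i}$ is within $T$ of $W(x)$. This contradicts Lemma \ref{lem: gates}.
\end{proof}

\subsection{The norm of the Gromov product kernel}\label{subsec: norm}

The constant $\theta$ is now fixed, so that implied constants may depend on it and remain absolute.

\begin{lemma}\label{lem: degree}
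A.a.s.\ every path of length at least $k/4$ lies on at most $k^{3}D$ faces.
\end{lemma}
\begin{proof}
Fix a reduced word of length $\lceil k/4\rceil$, a cyclic offset, and an orientation. The number of relators containing the word in this way is hypergeometric, with mean $O(D)$. It exceeds $k^{2}D/2$ with probability at most $e^{-k^{2}/2}$ for large $k$. Now sum over the words, the $k$ offsets and the two orientations.
\end{proof}

\begin{lemma}\label{lem: fine}
For $d<1/4+\theta$, a.a.s.\ $\sup_{t}\|K_{t}\|\leq k^{O(1)}\sqrt{D}$.
\end{lemma}
\begin{proof}
We may restrict to $|x|,|y|\geq t$. By Lemmas \ref{lem: local}, \ref{lem: existence} and \ref{lem: uniqueness},
\begin{equation}\label{eq: linear}
K_{t}(x,y)=\one[\rho'\leq T]+\one[\rho'>T]\cdot\#\{\text{shortcuts of cost at most }T\},
\end{equation}
and when $\rho'>T$ the number of these shortcuts is $0$ or $1$.

For each $x$, write the $1$-skeleton of $A(x)$ as a union of $O(1)$ simple paths of length at most $k/3$. Add the points of $W(x)$ to this list as marked paths of length zero. By the girth, two such paths are disjoint or meet in a single subpath. The \emph{pattern} of $(x,y)$ records $j(x)-t$, $j(y)-t$, the lengths and markings in the two lists, and, for every two of these paths, the position and direction of their intersection on each. There are $k^{O(1)}$ patterns.

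The indicator of a given pattern has norm $k^{O(1)}$, since it is a product of $O(1)$ kernels of the following kinds. A condition on $x$ alone, or on $y$ alone, has norm at most $1$. A path of $x$ and a path of $y$ have a prescribed intersection exactly when two sequences of vertices agree and at most two further pairs of vertices differ; this condition has norm at most $4$. Finally, the indicator that the two paths are disjoint is $1$ minus a sum of $k^{O(1)}$ kernels of the previous kind.

Fix a pattern. It determines the abstract graph $A\cup B$, with the subsets $A$, $B$, $W(x)$ and $W(y)$. Hence it determines $\rho'$ and $T$. It also determines the list of non-backtracking paths $\omega$ that satisfy the first two conditions for a shortcut and have cost at most $T$. The graph has $O(1)$ branch points, $O(k)$ edges and girth at least $0.9k$, so the list has $k^{O(1)}$ entries. By \eqref{eq: linear}, it remains to show, for each entry $\omega$, that the statement `$\omega$ is the arc of some shortcut' agrees on this pattern with a kernel of norm $k^{O(1)}\sqrt{D}$.

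Write $\omega=uv$, with $u$ in $A$ and $v$ in $B$. One of these has length at least $k/4$, and by symmetry we suppose it is $u$. Given the pattern, the path $u$ in $X$ is determined by $x$, and $v$ is determined by $y$. Let $b(y)$ consist of the word read by $v$ and the set of labels of the edges of $B$ leaving its terminal vertex. The statement depends on $y$ only through $b(y)$. If it holds, then $v$ reads the continuation of $u$ along one of the faces containing $u$. By Lemma \ref{lem: degree}, for each $x$ it holds for at most $2^{2n}k^{3}D$ values of $b$. Lemma \ref{lem: messages} completes the proof.
\end{proof}

\section{The Cowling--Haagerup constant of random groups}\label{sec: proofs}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{mainthm: uniform}]
Let $\epsilon$ be as in Lemma \ref{lem: random laplacian}. Since $\Lambda\geq 1$, by taking $c$ small we may assume that $\epsilon\leq 1$. Choose $N$ independent uniform elements of $\mathcal{C}(n,k)$. Adding further uniformly chosen words to replace any repetitions gives a set $R$ with the correct distribution, so we may suppose that all the chosen words are relators of $\Gamma$.

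Let $m=\lfloor k/2\rfloor+1$ and $l=k-m$, so that $1\leq l<m$. Write each chosen word as $ww'$, with $|w|=m$ and $|w'|=l$. Let $\nu$ and $\nu'$ be the empirical distributions of the words $w$ and $w'$. In any quotient of $\Gamma$ we have $w'=w^{-1}$, so the identity required in Lemma \ref{lem: criterion} holds. By Lemma \ref{lem: random laplacian}, both spectral conditions hold with probability at least $1-q^{-k}$. On this event, every infinite quotient $G$ of $\Gamma$ satisfies $\Lambda(G)\geq 1/(22\epsilon k^{2})$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mainthm: order} and \ref{mainthm: sharp}]
A.a.s.\ $\Gamma$ is infinite. As $a\leq k/4+1$ and $n$ is fixed, Theorem \ref{mainthm: uniform} gives the lower bound $k^{-3}q^{(d-1/4)k/2}$ for large $k$, for $\Gamma$ and all its infinite quotients. For $d\leq 1/4$ the lower bound in Theorem \ref{mainthm: sharp} follows from $\Lambda\geq 1$.

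The upper bound in Theorem \ref{mainthm: order} follows from Lemmas \ref{lem: reduction} and \ref{lem: crude}, with $\bar{d}=d$ and $\varepsilon=(1/2-d)/4$. The upper bound in Theorem \ref{mainthm: sharp} follows from Lemmas \ref{lem: reduction} and \ref{lem: fine}, with $d_{0}=1/4+\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
A.a.s.\ both groups are torsion-free non-elementary hyperbolic, so their von Neumann algebras are $\mathrm{II}_{1}$ factors. By Theorem \ref{mainthm: order}, a.a.s.
$$\Lambda(\Gamma')\geq(k')^{-3}q^{(d'-1/4)k'/2}.$$
Take $C'$ sufficiently large. In cases $i)$ and $ii)$, this lower bound exceeds the upper bound for $\Lambda(\Gamma)$ in Theorem \ref{mainthm: sharp}. In case $iii)$, it exceeds the upper bound in Theorem \ref{mainthm: order}. Hence a.a.s.\ $\Lambda(\Gamma')>\Lambda(\Gamma)$, and the result follows from the invariance properties recalled in Section \ref{sec: multipliers}.
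\end{proof}

\end{document}
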